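\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\cP}{\mathcal P}

\title{Traces and moments of hyperelliptic $L$-functions of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Frobenius classes $\Theta_P\in\USp(2n)$ of the curves $y^2=P(x)$, where $P\in\F_q[x]$ is prime of degree $2n+1$, the field is fixed and $n\to\infty$. We prove an equidistribution theorem for these classes with an error term that decays exponentially in $n$ when $q$ is large enough. It yields the moment and ratios conjectures of Andrade, Jung and Shamesaldeen, with a power saving, in every order and for all $q$ large in terms of the order. Only the first two moments were known. It also determines the moments of traces of $\Theta_P$ arbitrarily far into the non-Gaussian range, and hence the level densities for any prescribed Fourier support, again for large fixed $q$.

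The main ingredient is a vanishing theorem for the homology of pure braid groups with symplectic coefficients, which we derive from the Koszul property of a ring of coinvariants.
\end{abstract}

\maketitle

\section{Introduction}

For a finitely supported sequence $\mathbf a=(a_1,a_2,\ldots)$ of nonnegative integers put $\ell(\mathbf a)=\sum a_j$, $|\mathbf a|=\sum ja_j$ and
$$M(\USp(2n),\mathbf a)=\int_{\USp(2n)}\prod_j\tr(U^j)^{a_j}\,\mathrm dU.$$
This is a moment of independent Gaussians when $|\mathbf a|\le 2n+1$ \cite{DS94,HR03}. Entin and Pirani \cite{EP24} found the non-Gaussian terms for $|\mathbf a|\le 4n+1$ by averaging over hyperelliptic curves $y^2=h(x)$ of genus $n$ over $\F_q$ and letting $q\to\infty$.

The conjectures of Katz and Sarnak \cite{KS99} on zeros, and those of \cite{CFKRS05} on moments of $L$-functions, concern the opposite limit, in which $q$ is fixed and $n\to\infty$. When $h$ runs over all monic squarefree polynomials, character sum methods reach up to about $|\mathbf a|=4n$ in this limit \cite{Rud10,ERR13}. For $q$ large but fixed, all moments of the $L$-functions in this family were obtained by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW23} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR24}. Wang \cite{Wan24} extended their work to ratios and low-lying zeros.

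Much less is known when the conductor is prime. Over $\Z$ the first moment is due to Jutila \cite{Jut81}, and the second was found under GRH by Baluyot and Pratt \cite{BP22}. Over $\F_q[x]$ the first two moments were computed by Andrade and Keating \cite{AK13}; see \cite{BF20,Mcm26} for refinements. Andrade, Jung and Shamesaldeen \cite{AJS21} conjectured formulae for all moments and ratios. For traces, the Weil bound stops at the edge of the Gaussian range. As far as we know, there was no fixed $q$ for which the third moment, or the mean of a single trace beyond that range, had been determined. We obtain all these quantities for large fixed $q$.

Let $q$ be an odd prime power and let $\cP_d$ be the set of monic primes of degree $d$ in $\F_q[x]$. For $P\in\cP_{2n+1}$ the Frobenius class $\Theta_P$ of $y^2=P(x)$ is the conjugacy class in $\USp(2n)$ with
$$L(s,\chi_P)=\sum_{f\text{ monic}}\Big(\frac Pf\Big)q^{-s\deg f}=\det(1-q^{1/2-s}\Theta_P).$$
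For a class function $F$ on $\USp(2n)$, we write $\langle F\rangle$ for the mean of $F(\Theta_P)$ over $\cP_{2n+1}$.

The irreducible representations $V_\lambda$ of $\USp(2n)$ are indexed by partitions $\lambda$ with $\ell(\lambda)\le n$ parts. The character of $V_\lambda$ is a polynomial $\spc_\lambda(p_1,p_2,\ldots)$ in the traces $p_j=\tr(U^j)$, and this polynomial can be chosen independently of $n$ (see \S\ref{sec: equi}). Put
$$\hat F(\lambda)=\int_{\USp(2n)}F\,\spc_\lambda\,\mathrm dU,\qquad \|F\|=\sum_{\ell(\lambda)\le n}|\hat F(\lambda)|\dim V_\lambda .$$
The arithmetic enters through the following constants. Let $\mathbb X$ be the random completely multiplicative function on monic polynomials whose values at primes are independent uniform signs. With $\Lambda$ the von Mangoldt function, define
\begin{equation}\label{eq: c}
t_j=-q^{-j/2}\sum_{\deg f=j}\Lambda(f)\mathbb X(f),\qquad c_\lambda=\E\,\spc_\lambda(t_1,t_2,\ldots).
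\end{equation}
In particular $c_\emptyset=1$. Our main result is the following.

\begin{thm}\label{thm: main}
Let $n\ge2$ and $0\le m\le n$. Every continuous class function $F$ on $\USp(2n)$ satisfies
$$\Big|\langle F\rangle-\sum_{|\lambda|\le m}c_\lambda\hat F(\lambda)\Big|\le 4^{2n+1}q^{-m/8}\|F\|.$$
\end{thm}

The term $\lambda=\emptyset$ is the Haar integral of $F$. The test functions of interest have $\|F\|\le C^n$ with $C$ independent of $q$. Taking $m$ close to $n$ therefore gives an exponentially small error once $q$ exceeds a constant.

To state the consequence for $L$-values, let $z\in\C^r$ and $y\in\C^k$. For a monic prime $Q$ write $z_{i,Q}=(q^{-1/2}z_i)^{\deg Q}$, and likewise for $y$. Put
$$Y(z,y)=\frac{\prod_{i,j}(1-z_iy_j)}{\prod_{i\le i'}(1-z_iz_{i'})\prod_{j<j'}(1-y_jy_{j'})},\qquad
\mathcal A(z,y)=\prod_Q\frac1{2Y(z_Q,y_Q)}\sum_{\pm}\frac{\prod_j(1\pm y_{j,Q})}{\prod_i(1\pm z_{i,Q})}.$$

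\begin{thm}\label{thm: ratios}
Fix integers $r\ge1$, $k\ge0$ and a number $0\le\rho<1$. There is $q_0=q_0(r,k,\rho)$ such that for every odd $q\ge q_0$, uniformly in $|z_i|=1$ and $|y_j|\le\rho$,
$$\left\langle\frac{\prod_{i=1}^r\det(1-z_i\Theta_P)}{\prod_{j=1}^k\det(1-y_j\Theta_P)}\right\rangle
=\sum_{\epsilon\in\{\pm1\}^r}Y(z^\epsilon,y)\,\mathcal A(z^\epsilon,y)\prod_{i=1}^rz_i^{n(1-\epsilon_i)}+O(q^{-n/9}).$$
Here $z^\epsilon=(z_i^{\epsilon_i})_i$, and the singularities of the sum are removable. In particular
$$\big\langle L(\tfrac12,\chi_P)^r\big\rangle=\mathcal Q_r(n)+O(q^{-n/9}),$$
where $\mathcal Q_r$ is a polynomial with leading term $\mathcal A(1,\ldots,1)\,(2n)^{r(r+1)/2}\prod_{1\le i\le j\le r}(i+j)^{-1}$.
\end{thm}

These are the main terms predicted in \cite{AJS21}. Implied constants, here and below, may depend on $q$ and on the other fixed parameters, but never on $n$.

Theorem \ref{thm: main} rests on a topological statement. The braid group $B_{2n+1}$ acts symplectically on the first cohomology of a hyperelliptic curve of genus $n$, and hence on each $V_\lambda$. Let $PB_{2n+1}$ be the pure braid group.

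\begin{thm}\label{thm: vanishing}
Let $n\ge2$ and $\ell(\lambda)\le n$. Then $H_i(PB_{2n+1};V_\lambda)=0$ whenever $4i<\min(|\lambda|,n)$.
\end{thm}

Expanding in irreducible characters and treating each one cohomologically is the strategy of Sawin \cite{Saw20} and of \cite{BDPW23}. The closest earlier results concern the full braid group: its stable homology with coefficients in $V_\lambda$ is computed in \cite{BDPW23}, and a stable range independent of $\lambda$ is proved in \cite{MPPR24}. To detect primes one has to twist $V_\lambda$ by representations of the symmetric group, which is what the pure braid group provides. Homological vanishing was applied to other sums over primes by Ellenberg and Shusterman \cite{ES26} and by Ma \cite{Ma26}.

Our proof of Theorem \ref{thm: vanishing} has two parts. The first is a stability criterion (\S\ref{sec: stability}): if the ring of coinvariants of a braided vector space is Koszul and stabilizes, then its homology stabilizes with slope $1/3$. The argument uses the complex of Ellenberg, Venkatesh and Westerland \cite{EVW16} in a comparison modelled on \cite{MPPR24}. The Koszul property replaces the arithmetic groups and connectivity theorems used there, and we verify it by writing down the invariants (\S\ref{sec: coinvariants}). The second part (\S\ref{sec: squares}) proves the vanishing when $n$ is very large. We never need the action of Frobenius on the stabilization maps, since the main terms come from small $\lambda$, where the Weil bound applies.

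\begin{rem}
We do not obtain a single $q$ that works for all moments. The same restriction occurs in \cite{MPPR24,Wan24}, and it comes from the exponential bound on Betti numbers. For the $r$-th moment, our proof gives some power saving as soon as $q>4^{8(r+2)}$.
\end{rem}

\subsection{Applications to traces and statistics of zeros}

Let $\eta_j$ be $1$ for even $j$ and $0$ for odd $j$. For an even Schwartz function $f$, and $U$ with eigenvalues $e^{2\pi i\theta_1},\ldots,e^{2\pi i\theta_{2n}}$, put $D_f(U)=\sum_{k}\sum_{u\in\Z}f(2n(\theta_k+u))$.

\begin{thm}\label{thm: traces}
Fix $r\ge1$ and $\alpha\ge1$. There is $q_0=q_0(r,\alpha)$ such that the following hold for every odd $q\ge q_0$.
\begin{enumerate}
\item[(i)] For $1\le j\le\alpha n$ we have $\langle\tr(\Theta_P^j)\rangle=-\eta_j\mathbf 1_{j\le2n}+O(q^{-n/9})$.
\item[(ii)] If $\ell(\mathbf a)=r$ and $|\mathbf a|\le\alpha n$, then
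$$\Big\langle\prod_j\tr(\Theta_P^j)^{a_j}\Big\rangle=M(\USp(2n),\mathbf a)+O\big(n^{\lfloor(r-1)/2\rfloor}\big).$$
\item[(iii)] If $f_1,\ldots,f_r$ are fixed even Schwartz functions with Fourier transforms supported in $[-\alpha,\alpha]$, then
$$\langle D_{f_1}\cdots D_{f_r}\rangle=\int_{\USp(2n)}D_{f_1}\cdots D_{f_r}\,\mathrm dU+O(1/n).$$
\end{enumerate}
\end{thm}

For powers $j$ of size $n$, the natural scale in (ii) is $n^{r/2}$. Part (iii) gives the Katz--Sarnak prediction for the $r$-level density by inclusion-exclusion.

\begin{rem}
Part (i) evaluates a double sum of Legendre symbols over primes. Removing the higher prime powers from the explicit formula \eqref{eq: explicit} below gives, for $n\le j\le\alpha n$,
$$\frac1{|\cP_{2n+1}|}\sum_{P\in\cP_{2n+1}}\sum_{Q\in\cP_j}\Big(\frac PQ\Big)=-\frac{q^{j/2}}j\Big(\eta_j\mathbf 1_{j>2n}+O(q^{-n/9})\Big).$$
So for even $j$, the Chebyshev bias towards non-residues sets in exactly when $\deg Q$ passes $\deg P$.
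\end{rem}

\section{Prime conductors and equidistribution}\label{sec: equi}

Here we deduce Theorem \ref{thm: main} from Theorem \ref{thm: vanishing}. We identify $\C[p_1,p_2,\ldots]$ with the ring of symmetric functions and use the notation of \cite{Mac95}. By $\spc_\lambda$ we mean the universal symplectic character \cite{KT87}. It has the form
\begin{equation}\label{eq: littlewood}
\spc_\lambda=s_\lambda+\sum_\kappa\pm s_{\lambda/\kappa},
\end{equation}
where $\kappa$ runs over certain distinct nonempty partitions contained in $\lambda$. Thus the bases $(\spc_\lambda)$ and $(s_\lambda)$ are related by a matrix that is unitriangular with respect to inclusion. The explicit formula reads
\begin{equation}\label{eq: explicit}
\tr(\Theta_P^j)=-q^{-j/2}\sum_{\deg f=j}\Lambda(f)\Big(\frac Pf\Big).
\end{equation}
In this section $n\ge2$ and $d=2n+1$, so that $d|\cP_d|\ge q^d-2q^{d/2}\ge q^d/2$.

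\begin{lem}\label{lem: small}
If $|\lambda|\le n$, then $|\langle\spc_\lambda\rangle-c_\lambda|\le4^{2n+1}q^{-n/2}$.
\end{lem}

\begin{proof}
Let $f$ be monic of degree at most $n$. If $f$ is a square, then $(\frac Pf)=1=\mathbb X(f)$ for all $P\in\cP_d$. Otherwise $\E\,\mathbb X(f)=0$, and the Weil bound gives $|\sum_{P\in\cP_d}(\frac Pf)|\le(n+2)q^{d/2}/d$. Compare \eqref{eq: c} with \eqref{eq: explicit}, using $\sum_{\deg f=j}\Lambda(f)=q^j$. For every monomial $p_\mu$ with $|\mu|\le n$ we get
$$|\langle p_\mu\rangle-\E\,p_\mu(t_1,t_2,\ldots)|\le2(n+2)q^{(|\mu|-d)/2}\le2(n+2)q^{-n/2}.$$
It therefore suffices to show that the coefficients of $\spc_\lambda$ in the basis $(p_\mu)$ have absolute sum at most $2^{|\lambda|}$.

The $p_\mu$ are orthogonal for the Hall norm, with $\|p_\mu\|_H^2=z_\mu$ and $\sum_{|\mu|=k}z_\mu^{-1}=1$. By Cauchy--Schwarz, the coefficient sum of a homogeneous function is at most its Hall norm. The coproduct $\Delta$ preserves the orthogonality of the $p_\mu$ and multiplies $\|p_\mu\|_H^2$ by $2^{\ell(\mu)}$. Hence $\sum_\kappa\|s_{\lambda/\kappa}\|_H^2=\|\Delta s_\lambda\|_H^2\le2^{|\lambda|}$. There are at most $2^{|\lambda|}$ partitions $\kappa\subset\lambda$, so \eqref{eq: littlewood} and Cauchy--Schwarz finish the proof.
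\end{proof}

\begin{lem}\label{lem: large}
If $\ell(\lambda)\le n$, then $|\langle\spc_\lambda\rangle|\le4^{2n+1}q^{-\min(|\lambda|,n)/8}\dim V_\lambda$.
\end{lem}

\begin{proof}
Fix a prime $l\nmid q$. Let $\mathrm{Conf}_d$ be the scheme of monic squarefree polynomials $h$ of degree $d$ over $\Z[1/2l]$, and let $\mathrm{PConf}_d$ be the $S_d$-cover obtained by ordering the roots. The first cohomology of the curves $y^2=h(x)$ gives a lisse sheaf $\mathcal V_\lambda$ on $\mathrm{Conf}_d$. It is pure of weight $|\lambda|$, with trace function $q^{|\lambda|/2}\spc_\lambda(\Theta_h)$.

The scheme $\mathrm{PConf}_d$ is the complement of a relative normal crossings divisor in a smooth proper scheme. Since the base has generic characteristic zero, $\mathcal V_\lambda$ is tame along this divisor. The cohomology of $\mathrm{PConf}_d$ with these coefficients is therefore the same over $\overline\F_q$ and over $\C$, as a representation of $S_d$ \cite[Exp.~XIII]{SGA1}; compare \cite[\S7]{EVW16}. By Poincar\'e duality, every representation $\xi$ of $S_d$ satisfies
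$$\dim H_c^{2d-i}(\mathrm{Conf}_{d,\overline\F_q},\mathcal V_\lambda\otimes\xi)=\dim H_i(B_d;V_\lambda\otimes\xi).$$
By Theorem \ref{thm: vanishing} this is zero for $4i<\min(|\lambda|,n)$. Its sum over $i$ is at most $2^{d-1}\dim V_\lambda\dim\xi$, because $B_d$ has a classifying space with $2^{d-1}$ cells \cite{Sal94}. The Lefschetz trace formula and Deligne's bound \cite{Del80} now give
$$\Big|\sum_{h\in\mathrm{Conf}_d(\F_q)}\tr(\pi_h\mid\xi)\,\spc_\lambda(\Theta_h)\Big|\le2^{d-1}\dim\xi\,\dim V_\lambda\;q^{d-\min(|\lambda|,n)/8},$$
where $\pi_h\in S_d$ is the Frobenius permutation of the roots of $h$.

Let $\mathrm{std}$ be the standard $(d-1)$-dimensional representation of $S_d$. The sum $\sum_j(-1)^j\tr(\pi\mid\wedge^j\mathrm{std})=\det(1-\pi\mid\mathrm{std})$ equals $d$ if $\pi$ is a $d$-cycle and $0$ otherwise. Sum the last estimate over $\xi=\wedge^j\mathrm{std}$, whose dimensions add up to $2^{d-1}$, and divide by $d|\cP_d|$.
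\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We may assume $\|F\|<\infty$, so that $F=\sum\hat F(\lambda)\spc_\lambda$ converges uniformly. Apply Lemma \ref{lem: small} to the terms with $|\lambda|\le m$ and Lemma \ref{lem: large} to the others.
\end{proof}

The proof of Theorem \ref{thm: vanishing} occupies \S\S\ref{sec: stability}--\ref{sec: assembly}, where all vector spaces are complex.

\section{A stability criterion for braid groups}\label{sec: stability}

Let $(W,\sigma)$ be a braided vector space, so that the generator $\sigma_j$ of $B_d$ acts on $W^{\otimes d}$ by $\sigma$ in positions $j,j+1$. Put $H_{i,d}=H_i(B_d;W^{\otimes d})$. We call $d$ the \emph{weight} and $i$ the \emph{degree}. The \emph{ring of coinvariants} is
$$A=\bigoplus_{d\ge0}H_{0,d}.$$
It is the quadratic algebra generated by $W$ with relations $\im(1-\sigma)$. Recall that $A$ is \emph{Koszul} if $\Tor_j^A(\C,\C)$ is concentrated in weight $j$ for every $j$.

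We use the standard cellular model for $H_{i,d}$. Let $T=\bigoplus_dW^{\otimes d}$ be the coalgebra whose coproduct has components
$$\sum_\pi\mathrm{sgn}(\pi)\tilde\pi:\ W^{\otimes(a+b)}\to W^{\otimes a}\otimes W^{\otimes b}.$$
Here $\pi$ runs over the shortest representatives of $(S_a\times S_b)\backslash S_{a+b}$, and $\tilde\pi\in B_{a+b}$ is the positive lift of a reduced word for $\pi$. Let $R$ be the cobar construction of $T$. This is a differential graded algebra, the sum of the spaces $T_{d_1}\otimes\cdots\otimes T_{d_k}$ with all $d_j\ge1$. We place such a summand in weight $d=\sum d_j$ and degree $d-k$. Then $R_d$ is the Salvetti, or Fox--Neuwirth, complex of $B_d$ with coefficients in $W^{\otimes d}$, so that
\begin{equation}\label{eq: cobar}
H_i(R_d)\cong H_{i,d},
\end{equation}
naturally in $(W,\sigma)$. See \cite{Sal94} and, in dual form, \cite{ETW17}.

Let $K=T\otimes A$ be the twisted tensor product associated with $R\to H_0(R)=A$. This is the complex of \cite[\S4]{EVW16}. Its part of degree $s$ and weight $b$ is
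$$W^{\otimes s}\otimes A_{b-s}=W^{\otimes b}\Big/\sum_{j>s}\im(1-\sigma_j).$$
Up to an overall sign the differential is $\partial=\sum_{i=1}^s(-1)^{i-1}\partial_i$, where $\partial_i$ is induced by $\sigma_{s-1}\cdots\sigma_i$. It is a complex of free right $A$-modules.

\begin{lem}\label{lem: K}
Suppose that $A$ is Koszul. If $b>0$ and $H_s(K)_b\ne0$, then $s\ge2$ and $b\le2s-1$.
\end{lem}

\begin{proof}
The presentation of $A$ says that $H_0(K)=\C$, in weight $0$, and that $H_1(K)=0$.

As in \cite{EVW16}, each $w\in W$ acts by zero on $H_*(K)$. To see this, put $\gamma=\sigma_b\cdots\sigma_1\in B_{b+1}$, so that $\gamma^{-1}\sigma_j=\sigma_{j+1}\gamma^{-1}$ for $j<b$. Then $\psi(x)=\gamma^{-1}(x\otimes w)$ defines a map on $K$ that raises degree and weight by one. We have $\partial_{i+1}\psi=\psi\partial_i$ and
$$\partial_1\psi(x)=\sigma_{s+1}^{-1}\cdots\sigma_b^{-1}(x\otimes w)=xw\quad\text{in }K.$$
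Hence $\partial\psi+\psi\partial$ is right multiplication by $w$.

The complex $K\otimes_A\C$ is $T$ with zero differential, and in it degree equals weight. Since $A$ acts trivially on $H_*(K)$, the hyperhomology spectral sequence takes the form
$$E^2_{j,s}=H_s(K)\otimes\Tor_j^A(\C,\C)\ \Longrightarrow\ T_{j+s}.$$
We argue by induction on $s\ge2$. If $(E^2_{0,s})_b=H_s(K)_b$ is nonzero, then it either survives or receives a nonzero differential. In the first case $b=s$. In the second, the differential comes from $E_{j,s'}$ with $j\ge2$ and $s'=s-j+1$, and the Koszul property gives $H_{s'}(K)_{b-j}\ne0$. If $s'=0$, then $b=j=s+1\le2s-1$. Otherwise $s'\ge2$, and by induction $b\le2s'-1+j\le2s-1$.
\end{proof}

\begin{prop}\label{prop: stability}
Suppose that $A$ is Koszul, and let $G$ be a group of automorphisms of $(W,\sigma)$.
\begin{enumerate}
\item[(i)] For $i\ge1$, the $G$-module $H_{i,d}$ has a finite filtration whose graded pieces are subquotients of modules $H_{p,d-b}\otimes W^{\otimes b}$ with $0\le p<i$ and $b\le3(i-p)$.
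\item[(ii)] Suppose that $W$ has a further grading by nonnegative integers, called \emph{colour}, which is preserved by $\sigma$ and $G$. Let $u\in W$ be a $G$-invariant element of colour $0$, and let $r\ge0$. Assume that left multiplication $u:A_{d-1}\to A_d$ is bijective in colours $\le r$ for all $d>r$. Then in each colour $\le r$ we have $H_{i,d}\cong H_{i,d+1}$ as $G$-modules, for all $d\ge r+3i+3$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the two-sided twisted tensor product $R\otimes T\otimes A=R\otimes K$. The complex $R\otimes T$ is quasi-isomorphic to $\C$ \cite[\S2.2]{LV12}. Filtering by the weight in $A$, we see that the natural map $R\otimes K\to A$ is a quasi-isomorphism of left $R$-modules.

Now filter by the weight $b$ in $K$. The part of the differential that links $R$ to $K$ lowers $b$. So $R$ is the subcomplex $b=0$, and in weight $d$ the quotient has graded pieces $R_{d-b}\otimes K_b$, $b\ge1$, with the untwisted differential. By the long exact sequence, $H_i(R_d)$ is built from subquotients of
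\begin{equation}\label{eq: pieces}
H_i(A_d)\qquad\text{and}\qquad H_p(R_{d-b})\otimes H_s(K)_b\quad(p+s=i+1,\ b\ge1).
\end{equation}
By Lemma \ref{lem: K}, a nonzero term of the second kind has $p<i$ and $b\le2s-1\le3(s-1)=3(i-p)$. Since $A$ lies in degree $0$ and $H_s(K)_b$ is a subquotient of $W^{\otimes b}$, this proves (i).

For (ii), regard $u$ as a cycle in $R_1$. Let $\bar R_d$ and $\bar A_d$ be the cones of left multiplication by $u$ on $R_{d-1}\to R_d$ and $A_{d-1}\to A_d$. Then $\bar R$ is a right $R$-module and $\bar R\otimes K\to\bar A$ is a quasi-isomorphism. Thus \eqref{eq: pieces} holds with $\bar R,\bar A$ in place of $R,A$.

We claim that $H_i(\bar R_d)$ vanishes in colours $\le r$ when $d>r+3i$. The term $H_i(\bar A_d)$ vanishes in these colours by assumption. The other terms have $p<i$ and $d-b>r+3p$. As colours are nonnegative, they vanish in colours $\le r$ by induction on $i$. The claim for $i$ and $i+1$, in weight $d+1$, gives (ii).
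\end{proof}

\section{Coinvariants of the Burau representation}\label{sec: coinvariants}

Let $\mathsf U_d=\C^d$ be the Burau representation of $B_d$ at the parameter $-1$. The generator $\sigma_j$ acts on the coordinates by
\begin{equation}\label{eq: burau}
(x_j,x_{j+1})\mapsto(2x_j+x_{j+1},\,-x_j).
\end{equation}
For $d=2n+1$ it is the direct sum of the invariant line through $(1,-1,\ldots,1)$ and the hyperplane $V=\{\sum x_j=0\}$. In the basis $e_j-e_{j+1}$ of $V$, the generators act by the Picard--Lefschetz formulae for a chain of vanishing cycles. So $V$ is the hyperelliptic monodromy representation \cite{ACa79}.

Fix $r\ge1$ and put $N=\Sym(\C^r)$. The identification $N^{\otimes d}=\Sym(\mathsf U_d\otimes\C^r)$ makes $N$ a braided vector space with an action of $\GL_r$. Writing $\mathbb S_\lambda$ for Schur functors, we have
\begin{equation}\label{eq: cauchy}
N^{\otimes d}=\bigoplus_{\ell(\lambda)\le r}\mathbb S_\lambda(\mathsf U_d)\otimes\mathbb S_\lambda(\C^r).
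\end{equation}
Each polynomial degree is finite-dimensional, and duals and dimension counts below are taken one such degree at a time. Let $A^N$ be the ring of coinvariants of $N$.

\begin{lem}\label{lem: koszul}
The algebra $A^N$ is Koszul. Left multiplication by the constant polynomial $1\in N=A^N_1$ is a bijection $A^N_{d-1}\to A^N_d$ for $d>r$.
\end{lem}

\begin{proof}
The dual of $A^N_d$ is the ring $I_d$ of polynomials in a $d\times r$ matrix $(x_{ja})$ that are invariant under the row operations \eqref{eq: burau}. These operations preserve both the sum and the exterior product of rows $j$ and $j+1$. Therefore, for every set $J$ of columns, the sum of minors
$$\Delta_J=\sum_{|I|=|J|}\det(x_{ja})_{j\in I,\,a\in J}$$
belongs to $I_d$.

Order monomials lexicographically, with $x_{11}>\cdots>x_{1r}>x_{21}>\cdots$. If $J=\{a_1<\cdots<a_k\}$ and $k\le d$, the leading monomial of $\Delta_J$ is $x_{1a_1}\cdots x_{ka_k}$. Let $\tau$ be a semistandard tableau with at most $d$ rows and entries at most $r$, and let $\Delta_\tau$ be the product of the $\Delta_J$ over its columns. In the leading monomial $x^\tau$ of $\Delta_\tau$, the exponent of $x_{ja}$ is the number of entries $a$ in row $j$ of $\tau$. These monomials are distinct.

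We claim that they are the only leading monomials of invariants. For $d=2$, the element $\sigma_1$ is a nontrivial unipotent of $\GL_2$, so it fixes exactly one line in each irreducible representation. By \eqref{eq: cauchy}, the graded dimension of $I_2$ counts the tableaux with at most two rows, which proves the claim. For general $d$, expand $f\in I_d$ in the variables outside rows $j,j+1$. The coefficients are invariant under $\sigma_j$. Hence rows $j,j+1$ of the leading monomial of $f$ form a semistandard tableau. This holds for every $j$, so that monomial is some $x^\tau$.

It follows that the $\Delta_\tau$ form a basis of $I_d$. Left multiplication by $1$ is dual to setting the first row equal to zero. For $d>r$ this sends each $\Delta_\tau$ to the corresponding basis element of $I_{d-1}$, and the sets of tableaux are the same. This proves the second assertion.

Finally, take the monomials of $N$ as generators of $A^N$, so that words of length $d$ correspond to monomials in $(x_{ja})$. The space of relations is the annihilator of $I_2$. For the reversed order, its leading words are therefore exactly the pairs that do not form a tableau. The words containing no such pair are the tableaux with at most $d$ rows, and their number is $\dim A^N_d$. So they form a Poincar\'e--Birkhoff--Witt basis, and $A^N$ is Koszul by Priddy's theorem \cite[Ch.~4]{PP05}.
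\end{proof}

Next we bring in the symmetric group. Let $E=\C e_0\oplus E'$ be a finite-dimensional space, braided by the flip. Give $e_0$ colour $0$ and $E'$ colour $1$. Put $W=N\otimes E$, with the product braiding, and $u=1\otimes e_0$.

\begin{lem}\label{lem: W}
The ring of coinvariants $A$ of $W$ is Koszul, and $u:A_{d-1}\to A_d$ is bijective in colours $\le r$ for $d>r$.
\end{lem}

\begin{proof}
The braiding $\sigma_N$ of $N$ is unipotent in each polynomial degree, so $1+\sigma_N$ is invertible. Hence
$$\im(1-\sigma)=\big(\im(1-\sigma_N)\otimes\Sym^2E\big)\oplus\big(N^{\otimes2}\otimes\wedge^2E\big).$$
This says that $A$ is the Segre product $\bigoplus_dA_d^N\otimes\Sym^dE$. A Segre product of Koszul algebras is Koszul \cite[Ch.~3]{PP05}. The part of $\Sym^dE$ of colour $k\le d$ is $e_0^{d-k}\Sym^kE'$, so the second assertion follows from Lemma \ref{lem: koszul}.
\end{proof}

\section{The contribution of square moduli}\label{sec: squares}

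In this section $\lambda$ and $i$ are fixed and $d=2n+1$ is large.

\begin{prop}\label{prop: stable}
If $4i<|\lambda|$, then $H_i(PB_d;V_\lambda)=0$ for all sufficiently large odd $d$.
\end{prop}

The proof is a geometric version of Lemma \ref{lem: small}: only square moduli contribute, and their contribution factors like an Euler product.

We use the following spectral sequence; see \cite{Pet17} for a general treatment. Let $Z$ be a complex variety and $\Pi$ a finite poset. Let $\rho:Z\to\Pi$ be a map such that each $Z_\pi=\{\rho\ge\pi\}$ is a closed subvariety. Let $\mathcal U\subset\Pi$ be closed downwards, so that $Z^\circ=\rho^{-1}(\mathcal U)$ is open. For a local system $\mathcal G$ on $Z$ we have
\begin{equation}\label{eq: poset}
E_1^{p,s}=\bigoplus_{\substack{\pi_0<\cdots<\pi_p\\ \pi_0\in\mathcal U}}H_c^s(Z_{\pi_p},\mathcal G)\ \Longrightarrow\ H_c^{p+s}(Z^\circ,\mathcal G).
\end{equation}
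Indeed, the sheaves $\mathcal G|_{Z_{\pi_p}}$ indexed by these chains form a complex. Its stalk at $z$ computes the cohomology of the pair of posets $(\Pi_{\le\rho(z)},\Pi_{\le\rho(z)}\setminus\mathcal U)$ with coefficients in $\mathcal G_z$. The first poset has a greatest element. The second is empty if $z\in Z^\circ$, and has a greatest element otherwise. So the complex resolves the extension by zero of $\mathcal G|_{Z^\circ}$.

Fix $k\ge0$, and let
$$X=\{(z,x)\in\C^d\times\C^k:\ z_j\ne z_{j'}\text{ for }j\ne j',\ z_j\ne x_a\text{ for all }j,a\}.$$
Let $\Sigma_k\subset X$ be the closed subset on which $\prod_a(t-x_a)$ is a square in $\C[t]$.

\begin{lem}\label{lem: nonsquares}
If $d>2(k+i)$, then $H_i(PB_d;V^{\otimes k})\cong H_c^{2d+k-i}(\Sigma_k)$.
\end{lem}

\begin{proof}
For fixed $z$, the local system of $\sqrt{\prod_j(t-z_j)}$ on $\C\setminus\{z_j\}$ has $H^1_c=V$ and no other compactly supported cohomology. Let $\mathcal L$ be the local system of $\sqrt{\prod_{a,j}(x_a-z_j)}$ on $X$. Poincar\'e duality, the Leray spectral sequence and the K\"unneth formula give
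$$H_i(PB_d;V^{\otimes k})\cong H_c^{2d+k-i}(X,\mathcal L).$$
On $\Sigma_k$ we have $\prod_a(t-x_a)=h(t)^2$ with $h$ monic, and $\prod_jh(z_j)$ trivializes $\mathcal L$. By the long exact sequence, it is enough to show that $H_c^*(X\setminus\Sigma_k,\mathcal L)$ vanishes above degree $3d/2+2k$. This will follow if the fibres of the projection of $X\setminus\Sigma_k$ to $\C^k$ have no compactly supported cohomology above degree $3d/2$.

Such a fibre is the space of $d$ distinct ordered points of $C=\C\setminus\{x_a\}$. It carries the local system $\mathcal N^{\boxtimes d}$, where $\mathcal N$ has order exactly $2$. Apply \eqref{eq: poset} to $Z=C^d$, with $\Pi$ the partitions of $\{1,\ldots,d\}$ ordered from fine to coarse, and with $\mathcal U$ consisting of the finest one. Suppose that $\pi_p$ has $m$ blocks, $e$ of which have even size. Then $p\le d-m$. Since $H_c^2(C,\mathcal N)=0$, a nonzero term has $s\le m+e$. Hence $p+s\le d+e\le3d/2$.
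\end{proof}

\begin{lem}\label{lem: squares}
There are polynomials $\Phi_j(v)$, depending on $d$ but not on $k$, such that $\Phi_j$ has no terms of degree less than $j/4$ and
$$\sum_i\dim H_c^{2d+k-i}(\Sigma_k)\,v^i=\sum_{\substack{0\le j\le k\\ j\equiv k\ (2)}}\binom kj(k-j-1)!!\,\Phi_j(v).$$
\end{lem}

\begin{proof}
For odd $k$ the set $\Sigma_k$ is empty, and we put $\Phi_j=0$ for odd $j$. Let $k$ be even. Let $\Pi$ be the poset of partitions of the $d+k$ coordinates in which every block contains an even number of the $x_a$. Let $Z\subset\C^{d+k}$ be the set of points whose pattern of equal coordinates $\rho$ lies in $\Pi$. Let $\mathcal U$ consist of the partitions in which each $z_j$ is a singleton. Then $Z^\circ=\Sigma_k$, and $Z_\pi$ is a linear space whose dimension $|\pi|$ is the number of blocks of $\pi$.

Apply \eqref{eq: poset} with constant coefficients. A chain ending at $\pi$ contributes a line to the row $s=2|\pi|$, and that row is pure of weight $s$. So the sequence degenerates at $E_2$, and the first differential does not change the last element of a chain. Consequently
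$$H_c^m(\Sigma_k)\cong\bigoplus_{\pi\in\Pi}H^{m-2|\pi|}\big(\Pi_{\le\pi},\ \Pi_{<\pi}\cup(\Pi_{\le\pi}\setminus\mathcal U)\big),$$
where posets stand for their order complexes and the union is one of subcomplexes. The pair attached to $\pi$ is the product of the analogous pairs attached to the blocks of $\pi$. By the K\"unneth formula, the polynomial in the lemma equals
$$\sum_{\pi\in\Pi}\ \prod_{\text{blocks of }\pi}\phi_{a,b}(v).$$
Here a block has type $(a,b)$ if it contains $a$ of the $z_j$ and $2b$ of the coordinates of $x$. A class in $H^p$ of its pair contributes $v^{2a+2b-2-p}$ to $\phi_{a,b}$.

Chains of admissible partitions of such a block have length $p\le a+b-1$. So $\phi_{a,b}$ is divisible by $v^{a+b-1}$. We have $\phi_{0,1}=1$, and for every other type $a+b-1\ge b/2$. Let $\Phi_j$ be the above sum for $k=j$, restricted to partitions with no block of type $(0,1)$. All its terms have degree at least $j/4$. The formula follows by first choosing the blocks of type $(0,1)$.
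\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: stable}]
Let $V^{\langle j\rangle}\subset V^{\otimes j}$ be the space of traceless tensors. For $k\le n$, Weyl's decomposition \cite[\S17.3]{FH91} says that $V^{\otimes k}$ is the direct sum of $\binom kj(k-j-1)!!$ copies of $V^{\langle j\rangle}$, over $j\le k$ with $j\equiv k\pmod2$. Take $d>2(|\lambda|+i)$, and compare with Lemmas \ref{lem: nonsquares} and \ref{lem: squares}. By induction on $k\le|\lambda|$, the dimension of $H_i(PB_d;V^{\langle k\rangle})$ is the coefficient of $v^i$ in $\Phi_k$. This coefficient is zero for $k=|\lambda|>4i$, and $V_\lambda$ is a direct summand of $V^{\langle|\lambda|\rangle}$.
\end{proof}

\section{Assembling the vanishing theorem}\label{sec: assembly}

\begin{proof}[Proof of Theorem \ref{thm: vanishing}]
Put $d=2n+1$. The assumptions $4i<n$ and $n\ge2$ imply $3i\le n-2$, that is, $d\ge n+3i+3$. We use the space $W=N\otimes E$ of \S\ref{sec: coinvariants}, with $r=n$ and $\dim E=d$. Let $E_{d,k}$ be the part of $E^{\otimes d}$ of colour $k$.

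Suppose that $H_i(PB_d;V_\lambda)\ne0$. Every irreducible representation of $S_d$ occurs in $E^{\otimes d}$, so $H_i(B_d;V_\lambda\otimes E^{\otimes d})\ne0$. By \eqref{eq: cauchy}, this $\GL(E)$-module is a direct summand of $H_{i,d}$.

Every constituent $\mathbb S_\mu(E)$ of $H_{i,d}$ has $\mu_1\ge d-3i$, for any weight $d$. For $i=0$ this holds because $A_d=A_d^N\otimes\Sym^dE$. For larger $i$ it follows by induction from Proposition \ref{prop: stability}(i), since tensoring with $E$ only adds boxes to $\mu$. The module $\mathbb S_\mu(E)$ has a nonzero vector of colour $d-\mu_1$. We conclude that
\begin{equation}\label{eq: nonzero}
H_i(B_d;V_\lambda\otimes E_{d,k})\ne0\qquad\text{for some }k\le3i\le r.
\end{equation}

Now apply Proposition \ref{prop: stability}(ii) with $G=\GL_r$, as Lemma \ref{lem: W} allows. Take the multiplicity of $\mathbb S_\nu(\C^r)$ in colour $k$. By \eqref{eq: cauchy}, for every $\nu\subset\lambda$ the dimension of $H_i(B_{d'};\mathbb S_\nu(\mathsf U_{d'})\otimes E_{d',k})$ is independent of $d'\ge d$.

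For odd $d'$ we have $\mathsf U_{d'}=V\oplus\C$, so $\mathbb S_\nu(\mathsf U_{d'})$ has character $s_\nu(p_1+1,p_2+1,\ldots)$. By \eqref{eq: littlewood} it is the direct sum of $V_\nu$ and of representations $V_\kappa$ with $\kappa\subsetneq\nu$, and the multiplicities do not depend on $d'\ge d$. By induction on $|\nu|$, the dimension of $H_i(B_{d'};V_\nu\otimes E_{d',k})$ is also independent of odd $d'\ge d$.

Hence \eqref{eq: nonzero} holds for all odd $d'\ge d$. Since $B_{d'}$ acts on $E_{d',k}$ through $S_{d'}$, this forces $H_i(PB_{d'};V_\lambda)\ne0$ for all such $d'$, contrary to Proposition \ref{prop: stable}.
\end{proof}

\section{Application to moments and ratios}\label{sec: ratios}

The norm $\|\cdot\|$ is submultiplicative, and on the character of a representation it equals the dimension. Expanding in exterior and symmetric powers gives
\begin{equation}\label{eq: norms}
\|\det(1-zU)\|\le(1+|z|)^{2n},\qquad\|\det(1-yU)^{-1}\|\le(1-|y|)^{-2n}\quad(|y|<1).
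\end{equation}
Write $s_\lambda[y-z]$ for the value of $s_\lambda$ at $p_m=\sum_jy_j^m-\sum_iz_i^m$, and put
$$F_{z,y}=\exp\Big(\sum_{m\ge1}\frac{p_m}m\Big(\sum_jy_j^m-\sum_iz_i^m\Big)\Big).$$
On $\USp(2n)$ this is the ratio in Theorem \ref{thm: ratios}. For a symmetric function $f$ of $z_1,\ldots,z_r$ define
$$\mathcal S[f](z)=\sum_{\epsilon\in\{\pm1\}^r}Y(z^\epsilon,0)f(z^\epsilon)\prod_iz_i^{n(1-\epsilon_i)}.$$
We use the following classical facts; see \cite{KT87,BG06}.
\begin{enumerate}
\item[(a)] Littlewood's identity: $F_{z,y}=Y(z,y)\sum_\lambda\spc_\lambda\,s_\lambda[y-z]$ as formal power series.
\item[(b)] The $\spc_\lambda$ are orthonormal for the limit $\E_\infty$ of the Haar expectations as $n\to\infty$. This limit is the Gaussian expectation of \cite{DS94}.
\item[(c)] The Weyl character formula: for $\ell(\nu)\le r$, the function $(z_1\cdots z_r)^{-n}\mathcal S[s_\nu]$ is the Weyl character of $\USp(2r)$ attached to the weight $(n-\nu_r,\ldots,n-\nu_1)$. So it is zero or, up to sign, an irreducible character, and
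\begin{equation}\label{eq: dim}
\mathcal S[s_\nu](1,\ldots,1)=s_\nu(1,\ldots,1)\prod_{1\le i\le j\le r}\frac{2n-\nu_i-\nu_j+i+j}{i+j}.
\end{equation}
\item[(d)] The dual Cauchy identity: $\int_{\USp(2n)}\spc_\nu\prod_i\det(1-z_iU)\,\mathrm dU=\mathcal S\big[s_\nu[-z]\big]$ for $\ell(\nu)\le n$.
\end{enumerate}

Suppose that $f$ is symmetric, holomorphic and bounded by $1$ on the polydisc $|z_i|\le2$. Multiplying by the Vandermonde determinant and using Cauchy's estimate, we get $f=\sum f_\nu s_\nu$ with $f_\nu=O(2^{-|\nu|})$. By (c), $\mathcal S[f]$ extends continuously to the torus $|z_i|=1$, and there
\begin{equation}\label{eq: S bound}
\mathcal S[f]=O\big(n^{r(r+1)/2}\big).
\end{equation}

\begin{lem}\label{lem: A}
The function $\mathcal A(z,y)$ is holomorphic for $|z_i|,|y_j|<q^{1/4}$, and its Taylor series is $\sum_\lambda c_\lambda s_\lambda[y-z]$.
\end{lem}

\begin{proof}
The factor at $Q$ is an even function of $(z_Q,y_Q)$ with no quadratic term. So it is $1$ plus terms of degree at least $4$, and the product converges in the stated region. Substitute $p_m=t_m$ in (a) and take expectations. By independence, the left side becomes $\prod_Q\frac12\sum_\pm\prod_j(1\pm y_{j,Q})/\prod_i(1\pm z_{i,Q})$. Finally $Y(z,y)=\prod_QY(z_Q,y_Q)$, because $\prod_Q(1-(w/q)^{\deg Q})=1-w$.
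\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ratios}]
Put $Y_0=Y(z,y)/Y(z,0)$, which is a polynomial in $z$. We first show that
\begin{equation}\label{eq: coefficient}
\hat F_{z,y}(\lambda)=\mathcal S\big[Y_0\,s_\lambda[y-z]\big]\qquad\text{when }\ell(\lambda)\le n-k.
\end{equation}
Expand $\spc_\lambda F_{0,y}=\sum_\nu b_\nu(y)\spc_\nu$ in the ring of symmetric functions. By \eqref{eq: littlewood} and Pieri's rule, only $\nu$ with $\ell(\nu)\le\ell(\lambda)+k\le n$ occur. So (d) gives $\hat F_{z,y}(\lambda)=\mathcal S\big[\sum_\nu b_\nu s_\nu[-z]\big]$. By (a) and (b),
$$Y(z,0)\sum_\nu b_\nu s_\nu[-z]=\E_\infty[\spc_\lambda F_{0,y}F_{z,0}]=\E_\infty[\spc_\lambda F_{z,y}]=Y(z,y)s_\lambda[y-z].$$
This proves \eqref{eq: coefficient} as an identity of power series in $y$, and hence for $|y_j|<1$.

Apply Theorem \ref{thm: main} with $m=n-k$. By \eqref{eq: norms} we have $\|F_{z,y}\|\le4^{rn}(1-\rho)^{-2kn}$, so the error is $O(q^{-n/9})$ when $q$ is large enough. By \eqref{eq: coefficient} and Lemma \ref{lem: A}, the main term is $\mathcal S[Y_0\mathcal A_m]$, where $\mathcal A_m$ is the Taylor polynomial of $\mathcal A$ of degree $m$. On the polydisc of radius $2$ we have $\mathcal A-\mathcal A_m=O((2q^{-1/5})^n)$. By \eqref{eq: S bound}, replacing $\mathcal A_m$ by $\mathcal A$ costs $O(q^{-n/9})$ for large $q$. The expression $\mathcal S[Y_0\mathcal A]$ is the sum in the theorem.

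For the last assertion take $k=0$ and $z_i=1$. Expand $\mathcal A$ in Schur polynomials and apply \eqref{eq: dim} to each term.
\end{proof}

\section{Application to traces and statistics of zeros}\label{sec: traces}

Fix $r$ and $\alpha$. For $\mathbf j=(j_1,\ldots,j_r)$ with $1\le j_i\le2\alpha n$, put $F_{\mathbf j}=\prod_i\tr(U^{j_i})$. Newton's identity $p_j=\sum_i(-1)^{i-1}i\,e_ih_{j-i}$ gives $\|\tr(U^j)\|\le2n\,4^n\binom{j+2n}{2n}$. So $\|F_{\mathbf j}\|\le C^n$ with $C=C(r,\alpha)$. For large $q$, Theorem \ref{thm: main} therefore gives
\begin{equation}\label{eq: trace expansion}
\langle F_{\mathbf j}\rangle=\int_{\USp(2n)}F_{\mathbf j}\,\mathrm dU+\sum_{0<|\lambda|\le n}c_\lambda\hat F_{\mathbf j}(\lambda)+O(q^{-n/9}).
\end{equation}

\begin{lem}\label{lem: moves}
If $\hat F_{\mathbf j}(\lambda)\ne0$, then $\lambda_{r+1}\le r$. Uniformly in $\lambda\ne\emptyset$,
$$\hat F_{\mathbf j}(\lambda)=O\big(n^{\lfloor(r-1)/2\rfloor}\big),\qquad\sum_{\mathbf j}|\hat F_{\mathbf j}(\lambda)|=O(n^{r-1}).$$
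\end{lem}

\begin{proof}
Attach to $\lambda$ the set $S(\lambda)=\{\lambda_i+n+1-i:1\le i\le n\}$. In the Weyl character formula, the numerator of $\spc_\lambda$ is the determinant of the functions $\sin s\theta$, $s\in S(\lambda)$. We have $2\cos j\theta\sin s\theta=\sin(s+j)\theta+\sin(s-j)\theta$. So multiplication by $\tr(U^j)$ gives a signed sum over moves of one element $s$ to $s+j$ or $|s-j|$. Hence $|\hat F_{\mathbf j}(\lambda)|$ is at most the number of sequences of $r$ such moves from $S(\emptyset)=\{1,\ldots,n\}$ to $S(\lambda)$. If there is such a sequence, at most $r$ elements of $S(\lambda)$ exceed $n$, which means $\lambda_{r+1}\le r$.

View a sequence of moves as a directed graph on the integers involved, with $r$ edges. There are $O(1)$ possible shapes. Call a vertex \emph{pinned} if it lies in exactly one of $S(\emptyset)$ and $S(\lambda)$. There are at most $2r$ pinned vertices, and one of them is the source of an edge, since $\lambda\ne\emptyset$. At every other vertex the in-degree equals the out-degree.

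For fixed $\mathbf j$, one vertex of a connected component determines the others up to $O(1)$ choices. A component with a pinned vertex thus has $O(1)$ positions. So does a component with one edge and no pinned vertex, since that edge is a loop at some $j_i/2$. Every other component has at least two edges. It has $O(n)$ positions, because its earliest move starts in $S(\emptyset)$. There are at most $\lfloor(r-1)/2\rfloor$ such components, which gives the first bound.

For the second bound, note that each unpinned vertex is the source of an edge, so there are at most $r-1$ of them. Each takes $O(n)$ values, and the vertices determine $\mathbf j$ up to $O(1)$ choices.
\end{proof}

\begin{lem}\label{lem: c}
If $q$ is large in terms of $r$, then $\sum_{\lambda_{r+1}\le r}|c_\lambda|<\infty$. For every $q$, we have $c_\lambda=0$ if $\lambda\ne\emptyset$ and $\lambda_2\le1$.
\end{lem}

\begin{proof}
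Let $k=|\lambda|\ge2$. Lemmas \ref{lem: small} and \ref{lem: large}, applied in genus $k$, give $|c_\lambda|\le2\cdot4^{2k+1}q^{-k/8}\dim\mathbb S_\lambda(\C^{2k})$. If $\lambda_{r+1}\le r$, then $\mathbb S_\lambda(\C^{2k})$ embeds in a tensor product of $r$ symmetric and $r$ exterior powers of degree at most $k$. Its dimension is then at most $2^{5kr}$, and the first assertion follows.

For one variable $z$ and one variable $y$, each factor of $\mathcal A(z,y)$ equals $1$, since
$$\frac12\Big(\frac{1+y}{1+z}+\frac{1-y}{1-z}\Big)=\frac{1-zy}{1-z^2}=Y(z,y).$$
In this case $s_\lambda[y-z]=(y-z)y^a(-z)^b$ for $\lambda=(a+1,1^b)$, and $s_\lambda[y-z]=0$ when $\lambda_2>1$. The second assertion now follows from Lemma \ref{lem: A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: traces}]
For a single trace, the sum over $\lambda$ in \eqref{eq: trace expansion} vanishes by Lemmas \ref{lem: moves} and \ref{lem: c}. The integral equals $-\eta_j\mathbf 1_{j\le2n}$, since the only move from $S(\emptyset)$ to itself is the loop at $j/2$. This proves (i). Part (ii) follows from \eqref{eq: trace expansion}, the first bound of Lemma \ref{lem: moves}, and Lemma \ref{lem: c}.

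For (iii), Poisson summation gives
$$D_f(U)=\hat f(0)+\frac1n\sum_{j\ge1}\hat f\Big(\frac j{2n}\Big)\tr(U^j).$$
Multiply out $D_{f_1}\cdots D_{f_r}$. A term with $r'\ge1$ traces has coefficient $O(n^{-r'})$, and all its powers are at most $2\alpha n$. Apply \eqref{eq: trace expansion} with $r'$ in place of $r$. By the second bound of Lemma \ref{lem: moves} and by Lemma \ref{lem: c}, the partitions $\lambda\ne\emptyset$ contribute $O(n^{-r'}n^{r'-1})=O(1/n)$ in total.
\end{proof}

\begin{thebibliography}{CFKRS05}

\bibitem[ACa79]{ACa79} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).

\bibitem[AJS21]{AJS21} J. Andrade, H. Jung and A. Shamesaldeen, \emph{The integral moments and ratios of quadratic Dirichlet $L$-functions over monic irreducible polynomials in $\F_q[T]$}, Ramanujan J. 56 (2021).

\bibitem[AK13]{AK13} J. Andrade and J. Keating, \emph{Mean value theorems for $L$-functions over prime polynomials for the rational function field}, Acta Arith. 161 (2013).

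\bibitem[BDPW23]{BDPW23} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem[BF20]{BF20} H. Bui and A. Florea, \emph{Moments of Dirichlet $L$-functions with prime conductors over function fields}, Finite Fields Appl. 64 (2020).

\bibitem[BG06]{BG06} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).

\bibitem[BP22]{BP22} S. Baluyot and K. Pratt, \emph{Dirichlet $L$-functions of quadratic characters of prime conductor at the central point}, J. Eur. Math. Soc. 24 (2022).

\bibitem[CFKRS05]{CFKRS05} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

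\bibitem[DS94]{DS94} P. Diaconis and M. Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. 31A (1994).

\bibitem[EP24]{EP24} A. Entin and N. Pirani, \emph{Moments of traces of random symplectic matrices and hyperelliptic $L$-functions}, arXiv preprint (2024).

\bibitem[ERR13]{ERR13} A. Entin, E. Roditty-Gershon and Z. Rudnick, \emph{Low-lying zeros of quadratic Dirichlet $L$-functions, hyper-elliptic curves and random matrix theory}, Geom. Funct. Anal. 23 (2013).

\bibitem[ES26]{ES26} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem[ETW17]{ETW17} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[EVW16]{EVW16} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

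\bibitem[FH91]{FH91} W. Fulton and J. Harris, \emph{Representation Theory}, Springer, 1991.

\bibitem[HR03]{HR03} C. Hughes and Z. Rudnick, \emph{Mock-Gaussian behaviour for linear statistics of classical compact groups}, J. Phys. A 36 (2003).

\bibitem[Jut81]{Jut81} M. Jutila, \emph{On the mean value of $L(1/2,\chi)$ for real characters}, Analysis 1 (1981).

\bibitem[KS99]{KS99} N. Katz and P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999).

\bibitem[KT87]{KT87} K. Koike and I. Terada, \emph{Young-diagrammatic methods for the representation theory of the classical groups of type $B_n$, $C_n$, $D_n$}, J. Algebra 107 (1987).

\bibitem[LV12]{LV12} J.-L. Loday and B. Vallette, \emph{Algebraic Operads}, Springer, 2012.

\bibitem[Ma26]{Ma26} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.

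\bibitem[Mac95]{Mac95} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford, 1995.

\bibitem[Mcm26]{Mcm26} J. Macmillan, \emph{The mixed second moment of quadratic Dirichlet $L$-functions with prime conductors}, arXiv:2608.25721.

\bibitem[MPPR24]{MPPR24} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[Pet17]{Pet17} D. Petersen, \emph{A spectral sequence for stratified spaces and configuration spaces of points}, Geom. Topol. 21 (2017).

\bibitem[PP05]{PP05} A. Polishchuk and L. Positselski, \emph{Quadratic Algebras}, Amer. Math. Soc., 2005.

\bibitem[Rud10]{Rud10} Z. Rudnick, \emph{Traces of high powers of the Frobenius class in the hyperelliptic ensemble}, Acta Arith. 143 (2010).

\bibitem[Sal94]{Sal94} M. Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994).

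\bibitem[Saw20]{Saw20} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Wan24]{Wan24} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.

\end{thebibliography}

\end{document}
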